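\documentclass[12pt]{article}
\usepackage{latexsym,amsmath,amsfonts,amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\Prob}{{\mathbb P}}
\newcommand{\G}{{\cal G}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\de}{\delta}
\newcommand{\pr}[2]{\langle #1,#2\rangle}
\newcommand{\pf}[1]{\medskip\noindent{\bf #1.}}
\newcommand{\eop}{\hfill$\Box$\medskip}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\title{Empirical $L_p$ moments of random vectors via localization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a random vector in $\R^n$. Gu\'edon and Rudelson bounded the largest deviation, over a uniformly convex body, of the empirical $p$-th moments of linear functionals from the exact ones. Their bound and its later refinements contain a logarithmic factor. For $p>2$ we remove this factor, for every $X$ and every symmetric convex body, at the cost of one additive term: a quantile of the deviation in a single direction. For the Euclidean ball the quantile of level $c/n$ suffices. We also find the optimal level for general bodies. Finally, if $|X|_2=O(\sqrt n)$, we show that $O(n^{p/2})$ sample points are enough as soon as the linear functionals have bounded moments of some order greater than $p$. The main tool is a decomposition of the process into pieces indexed by a few subspaces of small dimension.
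\end{abstract}

\section{Introduction}

How large must a sample be to reproduce the $p$-th moments of all linear functionals of a random vector? Let $X_1,\dots,X_m$ be independent copies of a random vector $X\in\R^n$ with $0<\E|X|_2^p<\infty$. For $K\subset\R^n$ put
$$
V_p(K)=\sup_{y\in K}\Big|\frac1m\sum_{j=1}^m|\pr{X_j}{y}|^p-\E|\pr Xy|^p\Big|.
$$
Let $K$ be a symmetric convex body of radius $D=\max_{y\in K}|y|_2$, and set
$$
\kappa=\Big(\E\max_{j\le m}|X_j|_2^p\Big)^{1/p},\qquad
A=\frac{(D\kappa)^{p/2}}{\sqrt m},\qquad
B=\sup_{y\in K}\E|\pr Xy|^p .
$$
Extending a theorem of Rudelson \cite{R}, Gu\'edon and Rudelson \cite{GR} proved that if $K$ has modulus of convexity of power type $q$, where $2\le q\le p$, then
\begin{equation}\label{GR}
\E V_p(K)\le C\big(LA^2+A\sqrt{LB}\big)
\end{equation}
with $L=(\log m)^{2-2/q}$. The constant depends on $p$ and on the modulus.

The factor $L$ has since been reduced. Under the same hypothesis, Kosov \cite[Corollary 4.4]{K} replaced $LA^2$ by a quantity not exceeding $A^2+m^{-1}\log m\,\E\max_j\|X_j\|_{K^o}^p$, so that $L=\log m$ is admissible. Recently Dai, Kosov and Murasko \cite{DKM1,DKM2} considered bodies of power type $p>2$ and vectors with $\|X\|_{K^o}^p\le H$. It is shown in \cite{DKM2} that $m\ge C(H/B)(\eps^{-p}+\eps^{-2}\log 2n)$ points give $V_p(K)\le\eps B$ with high probability. By the coupon collector example, no bound in terms of these parameters alone can avoid the logarithm. (It can be avoided when the points need not be sampled independently, see \cite{PT}.)

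For many distributions, however, the logarithm is superfluous. Suppose that $K=B_2^n$ and $|X|_2=O(\sqrt n)$. Then $O(n^{p/2})$ points suffice if the linear functionals are uniformly subexponential \cite{ALPT}. Vershynin \cite{V} reached the same conclusion for $p>2$ under bounded moments of order $4p$, and Tikhomirov \cite{T} did so for $p=2$ under bounded moments of any order above $2$. Vershynin also raised the problem of understanding which distributions require logarithmic oversampling.

We show that for $p>2$ the logarithm is entirely accounted for by a one-dimensional quantity. For $0<\alpha<1$ let $w(K,\alpha)$ be the least $t\ge0$ such that
\begin{equation}\label{defw}
\Prob\Big(V_p(\{y\})>t,\ \max_{j\le m}|X_j|_2\le2\kappa\Big)\le\alpha
\quad\text{for every fixed }y\in K .
\end{equation}
This definition involves only sums of independent real random variables. Define also the effective dimension
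$$
r=\min\big\{m,\ D^2(\E|X|_2^p/B)^{2/p}\big\}\ge1 .
$$
If $K$ is a Euclidean ball, then $r\le n$ by H\"older's inequality.

\begin{theorem}\label{main}
Let $p>2$ and let $K\subset\R^n$ be a symmetric convex body. Set
$$
\ell=\begin{cases}\log(er)&\text{if $K$ is a Euclidean ball},\\
(\log(er))^{p/(p-2)}&\text{otherwise},\end{cases}
\qquad \alpha=\frac{e^{-\ell}}8,\qquad w=w(K,\alpha).
$$
Then, with a constant $C_p$ depending only on $p$,
\begin{equation}\label{mainE}
\E V_p(K)\le C_p\big(A^2+A\sqrt B+w\big)
\end{equation}
and
\begin{equation}\label{mainP}
\Prob\Big(V_p(K)>C_p\big(A^2+A\sqrt B+w\big),\ \max_{j\le m}|X_j|_2\le2\kappa\Big)\le\alpha .
\end{equation}
Moreover, \eqref{GR} holds for every such $K$ with $C=C_p$ and $L=\log(er)$.
\end{theorem}

The term $w$ in \eqref{mainP} is necessary for each individual distribution. Indeed, let $w^*$ be defined as in \eqref{defw} with $V_p(K)$ in place of $V_p(\{y\})$. Then
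$$
w\le w^*\le C_p\big(w+A^2+A\sqrt B\big).
$$
Thus, under the condition $m\ge\eps^{-2}(D\kappa)^p/B$, which has no logarithm, approximation within $O(\eps B)$ in each direction separately is equivalent to approximation within $O(\eps B)$ in all directions at once, at the same level $\alpha$. For the ball, $\alpha\ge1/(22n)$. In both cases the order of $\ell$ is optimal (Proposition \ref{sharp}).

Bernstein's inequality gives $w\le C_p(\ell A^2+A\sqrt{\ell B})$. For the ball, \eqref{mainE} therefore contains the expectation bounds of \cite{GR,K} and the sample size of \cite{DKM2} as its worst case. The last assertion of the theorem is a by-product which is close to Kosov's result; the main new statements are \eqref{mainE} and \eqref{mainP}. For non-Euclidean $K$ we do not recover the bounds of \cite{K,DKM2} in terms of $\|X\|_{K^o}$. The case $p=2$ is not covered.

The same method gives the following result for heavy-tailed vectors.

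\begin{theorem}\label{moments}
Let $s>p>2$, let $K\subset B_2^n$ be a symmetric convex body, and assume that $\E|\pr Xy|^s\le1$ for all $y\in K$. Put $R=2\max(\kappa,1)$. Then for every $a\ge1$ with $a>p-s/2$,
$$
\E V_p(K)\le C_{p,s,a}\Big(\frac{R^p}m+\frac{R^a}{\sqrt m}\Big).
$$
\end{theorem}

One can always take $a<p/2$. Hence, if $|X|_2=O(\sqrt n)$, then $m=C\eps^{-2}n^{p/2}$ points give $\E V_p(K)\le\eps$, and $m=C\eps^{-1}n^{p/2}$ points do so for $n\ge n_0(\eps)$. This lowers the order $4p$ in \cite{V} to any $s>p$, and the statement is false for $s=p$. For $s>2p-2$ we get the rate $n^{p/2}/m+\sqrt{n/m}$, which is the rate found in \cite{ACS} for moment tensors of isotropic sub-Gaussian vectors.

Several ingredients of the proofs are borrowed. The symmetrization scheme is that of \cite{GR}, and the splitting into levels goes back to \cite{BLM}. Gaussian smoothing combined with the variational formula for entropy comes from learning theory \cite{LST}, and was applied to random tensors in \cite{Z,AA}. We use the perceptron argument \cite{N}, its least squares version \cite{CLW}, and sample compression \cite{LW}; the decoupling in \cite{V} is of a similar nature. The stopping rule in Proposition \ref{local} is modelled on ball growing in graphs \cite{LR}. One-dimensional moments of order $\log n$ and the counting of connected sets appear in the study of Rademacher matrices \cite{LS,La}.

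Theorem \ref{main} is proved in Section \ref{sec2}. Section \ref{sec3} shows that the level $\alpha$ cannot be improved, and Section \ref{sec4} contains the proof of Theorem \ref{moments}. We write $a\lesssim b$ for $a\le Cb$. Unless stated otherwise, the constants $C,c>0$ depend only on $p$. The standard facts on Gaussian and Bernoulli processes which we use can be found in \cite{LT}.

\section{Uniform and pointwise deviation of the empirical $p$-moment}\label{sec2}

\subsection{Statement of the results}

Put $\gamma=p/(p-2)$, and write $\|\cdot\|_v$ for the $L_v$ norm of a random variable. We shall often use that for $T\ge0$ and $v\ge1$,
\begin{equation}\label{exp}
\E e^T\le e^b\quad\text{implies}\quad\|T\|_v\lesssim b+v .
\end{equation}
Theorem \ref{main} will follow from a statement about bounded vectors.

\begin{theorem}\label{core}
Let $K\subset B_2^n$ be a symmetric convex body, let $|X|_2\le1$, and let $M\ge1$ and $u\ge2$ satisfy
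\begin{equation}\label{N}
\sup_{y\in K}m\,\E|\pr Xy|^p\le M,\qquad m\,\E|X|_2^p\le e^uM .
\end{equation}
Set $Z=mV_p(K)$. Let $v=u$ if $K=B_2^n$, and $v=u^\gamma$ otherwise.

{\rm(i)} We have $\|Z\|_u\lesssim u+\sqrt{uM}$.

{\rm(ii)} Let $W\ge\sqrt M$ and $\la=v/W$. If
\begin{equation}\label{O}
m\,\E\big(\cosh(\la|\pr Xy|^p)-1\big)\le v\quad\text{for all }y\in K,
\end{equation}
then $\|Z\|_v\lesssim W$.
\end{theorem}

\pf{Proof of Theorem \ref{main}}
By homogeneity we may take $D=1$. Let $R\ge2\kappa$. The event $\Omega=\{\max_j|X_j|_2\le R\}$ has probability at least $1/2$. The events that $j$ is the only index with $|X_j|_2>R$ are disjoint, so
$$
m\,\E|X|_2^p{\bf 1}_{\{|X|_2>R\}}\le2\kappa^p .
$$
Let $\tilde X$ have the law of $X$ conditioned on $|X|_2\le R$. Replace each $X_j$ of norm greater than $R$ by a fresh copy of $\tilde X$. This produces a sample of $\tilde X$, whose deviation $\tilde V_p(K)$ satisfies
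\begin{equation}\label{trunc}
V_p(K)\le\tilde V_p(K)+2A^2+\frac1m\sum_{j=1}^m|X_j|_2^p{\bf 1}_{\{|X_j|_2>R\}} .
\end{equation}
The last term vanishes on $\Omega$ and has mean at most $2A^2$.

Now take $R=2\kappa$. The vector $\tilde X/R$ satisfies \eqref{N} with
$$
M=1+2mB/R^p,\qquad u=p\log(er).
$$
Note that $R^p\sqrt M/m\lesssim A^2+A\sqrt B$ and $\ell\le v\lesssim\ell\lesssim m$. Theorem \ref{core}(i) and \eqref{trunc} give the last assertion of Theorem \ref{main}.

Put $w'=1+2mw/R^p$. We claim that \eqref{O} holds for $\tilde X/R$ with $W=C_1(w'+\sqrt M)$, if $C_1$ is large enough. Then Theorem \ref{core}(ii), \eqref{trunc} and Markov's inequality in $L_v$ yield \eqref{mainE} and \eqref{mainP}.

Fix $y\in K$, let $f=|\pr{\tilde X}y/R|^p\in[0,1]$, and let $S=\sum_{j\le m}(f_j-f_j')$, where $f_j,f_j'$ are independent copies of $f$. Conditionally on $\Omega$, the $X_j$ are independent copies of $\tilde X$. Hence \eqref{defw} gives $\Prob(|S|>w'-1)\le4\alpha=e^{-\ell}/2$. By L\'evy's inequality, the partial sums started at any given index leave $[1-w',w'-1]$ with probability at most $e^{-\ell}$. The summands are bounded by $1$, so stopping at the successive exit times gives $\Prob(|S|>kw')\le e^{-k\ell}$ for all integers $k\ge0$. With $\theta=\ell/(2w')$, Jensen's inequality and symmetry give
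$$
\big(\E\cosh\theta(f-\E f)\big)^m\le\E\cosh\theta S\le\sum_{k\ge0}e^{(k+1)\ell/2-k\ell}\le e^{2\ell}.
$$
As $\ell\lesssim m$, we get $\E\cosh\theta(f-\E f)-1\lesssim v/m$. Next, $m\E f\le M$ and $\E f\le2B/R^p\le r^{-p/2}\lesssim1/v$. Therefore
$$
(\la\E f)^2\lesssim C_1^{-2}v/m\lesssim C_1^{-2},\qquad \la/\theta\lesssim C_1^{-1}.
$$
The claim follows from $2\cosh\la f\le\cosh2\la(f-\E f)+\cosh2\la\E f$ and from the inequality $\cosh(bx)-1\le b^2(\cosh x-1)$, valid for $0\le b\le1$.
\eop

The proof of Theorem \ref{core} rests on two lemmas. The first concerns fixed vectors $x_1,\dots,x_m\in B_2^n$. Put
$$
F(y)=\big(|\pr{x_j}y|^p\big)_{j\le m}\in\R^m,
$$
and assume that for some $M>0$ and $u\ge2$,
\begin{equation}\label{D}
\sup_{y\in K}|F(y)|_1\le M,\qquad\sum_{j=1}^m|x_j|_2^p\le e^uM .
\end{equation}
For $a\in\R^m$ let $\|a\|_{(v)}=\inf\{|a'|_1+\sqrt v\,|a''|_2: a=a'+a''\}$. Let $\eps=(\eps_j)$ be a vector of independent symmetric signs.

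\begin{lemma}\label{bern}
Let $K$ and $v$ be as in Theorem \ref{core}, assume \eqref{D}, and put $S=\sup_{y\in K}|\pr\eps{F(y)}|$. Then
$$
\|S\|_u\lesssim\sqrt{uM}\qquad\text{and}\qquad
\|S\|_v\lesssim\sqrt M+\sup_{y\in K}\|F(y)\|_{(v)} .
$$
\end{lemma}

The second lemma controls the last supremum for a random sample. Put $H(t)=\min(t,t^2)$ for $t\ge0$.

\begin{lemma}\label{sample}
Under the assumptions of Theorem \ref{core}{\rm(ii)}, let $\de=v^{-1/p}$ and
$$
Q=\sup_{y\in K}\sum_{j=1}^mH\big(\la|\pr{X_j}y|^p\big){\bf 1}_{\{|\pr{X_j}y|>\de\}} .
$$
Then $\|Q\|_v\lesssim v$.
\end{lemma}

Lemma \ref{bern} is proved in Sections \ref{smooth} and \ref{loc}. Lemma \ref{sample} is proved in Section \ref{conn}; its proof uses only part (i) of Theorem \ref{core}.

\pf{Proof of Theorem \ref{core}}
The vectors $x_j=X_j$ satisfy \eqref{D} with $M$ replaced by
$$
\hat M=M+Z+e^{-u}\sum_j|X_j|_2^p .
$$
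Since $\E\exp\sum_j|X_j|_2^p\le\exp(2e^uM)$ and $v\lesssim e^u$, \eqref{exp} gives $\|\hat M\|_q\lesssim M+\|Z\|_q$ for $q\in\{u,v\}$. By symmetrization and Lemma \ref{bern}, applied conditionally on the sample,
$$
\|Z\|_u\lesssim\sqrt{u(M+\|Z\|_u)} .
$$
This proves (i).

For (ii), split the coordinates of $F(y)$ into three groups. Those not exceeding $\de^p=1/v$ form a vector of Euclidean norm at most $(\hat M/v)^{1/2}$. Among the rest, those greater than $1/\la$ have sum at most $Q/\la$, and the others form a vector of Euclidean norm at most $\sqrt Q/\la$. Hence
$$
\|F(y)\|_{(v)}\le\hat M^{1/2}+\big(Q+\sqrt{vQ}\big)/\la .
$$
Symmetrization and Lemmas \ref{bern} and \ref{sample} give $\|Z\|_v\lesssim\sqrt{M+\|Z\|_v}+W$. As $W\ge\sqrt M\ge1$, this proves (ii).
\eop

\subsection{Gaussian smoothing}\label{smooth}

Let $\G_Y$ be the Gaussian measure with mean $Y$ and covariance $\eta^2\,{\rm Id}$. The Donsker--Varadhan inequality states that for bounded measurable $\varphi$,
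\begin{equation}\label{DV}
\int\varphi\,d\G_Y\le\frac{|Y|_2^2}{2\eta^2}+\log\int e^\varphi\,d\G_0 .
\end{equation}
Let $g=(g_j)$ be a standard Gaussian vector in $\R^m$. For $Y=(y,y')\in\R^{2n}$ write $Y_j=(\pr{x_j}y,\pr{x_j}{y'})\in\R^2$.

\begin{lemma}\label{level}
Let $x_1,\dots,x_m\in B_2^n$, $U\subset B_2^n\times B_2^n$ and $t,N,\sigma>0$. Let $\Phi:\R^2\to[-1,1]$ be $(1/t)$-Lipschitz and vanish on $tB_2^2$. Assume that for all $Y\in U$,
$$
\#\{j:|Y_j|_2>t/2\}\le N,\qquad\sum_j\Phi(Y_j)^2\le\sigma^2 .
$$
Then
$$
\E\sup_{Y\in U}\Big|\sum_jg_j\Phi(Y_j)\Big|\lesssim\frac1t\Big(\sqrt N+\sigma\sqrt{\log(e+m/N)}\Big).
$$
\end{lemma}

\pf{Proof}
We may assume that all $x_j\ne0$. Take $\eta=t/\sqrt{32\log(e+m/N)}$. For $\xi\in\R^{2n}$ let $I(\xi)=\{j:|\xi_j|_2>3t/4\}$. The $\G_Y$-probability that $j\in I(\xi)$ is $q_j(Y_j)$, where
$$
q_j(a)=\Prob(|a+\eta_jG|_2>3t/4),\qquad\eta_j=\eta|x_j|_2,
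$$
and $G$ is standard Gaussian in $\R^2$. If $|a|_2\le t/2$, then $q_j(a)\le e^{-t^2/(32\eta^2)}\le N/m$. Hence
\begin{equation}\label{size}
\int\#I(\xi)\,d\G_Y(\xi)\le2N\qquad(Y\in U).
\end{equation}
If $|a|_2\ge t$, then $q_j(a)\ge1/2$. Differentiating the Gaussian density in the formula for $1-q_j$, we also get
$$
|\nabla q_j(a)|_2\le\eta_j^{-1}\E|G|_2{\bf 1}_{\{\eta_j|G|_2\ge t/4\}}\le\frac4t\,\E|G|_2^2=\frac8t .
$$
So the function $\Psi_j=\Phi/q_j$ is $(34/t)$-Lipschitz, and $|\Psi_j|\le2|\Phi|$. Define
$$
T(\xi)=\sup_{Y\in U}\Big|\sum_{j\in I(\xi)}g_j\Psi_j(Y_j)\Big| .
$$
Since $\Phi=q_j\Psi_j$, we have $|\sum_jg_j\Phi(Y_j)|\le\int T\,d\G_Y$ for every $Y\in U$.

For fixed $\xi$, compare the process defining $T(\xi)$ on $B_2^n\times B_2^n$ with
$$
\frac{34}t\sum_{j\in I(\xi)}\big(g_j\pr{x_j}y+g_j'\pr{x_j}{y'}\big),
$$
where $g'$ is an independent copy of $g$. Both vanish at $Y=0$, so the Sudakov--Fernique inequality gives $\E T(\xi)\lesssim\sqrt{\#I(\xi)}/t$. Also $T(\xi)$ is a $2\sigma$-Lipschitz function of $g$, whence $\E e^{\theta(T-\E T)}\le e^{2\theta^2\sigma^2}$ for $\theta>0$. By \eqref{DV} and \eqref{size},
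$$
\sup_{Y\in U}\int T\,d\G_Y\le\frac{C\sqrt N}t+\frac1{\theta\eta^2}+\frac1\theta\log\int e^{\theta(T-\E T)}\,d\G_0 .
$$
The mean of the last term is at most $2\theta\sigma^2$ by Jensen's inequality. Take $\theta=1/(\sigma\eta)$.
\eop

We apply the lemma to the functions
$$
\varphi_t(a)=\big(\min(|a|^p,(2t)^p)-t^p\big)_+,\qquad t=\tfrac12,\tfrac14,\tfrac18,\dots
$$
All sums over $t$ run over these values. For $|a|\le1$ we have $\sum_t\varphi_t(a)=|a|^p$.

\begin{proposition}\label{net}
Let $K\subset B_2^n$ be a symmetric convex body and assume \eqref{D}. For $0<\rho\le1$ let $U_\rho$ be the set of pairs $(y,y')\in K\times K$ with $|F(y)-F(y')|_2\le\rho\sqrt M$. Then
\begin{equation}\label{modulus}
\E\sup_{(y,y')\in U_\rho}|\pr g{F(y)-F(y')}|\lesssim\sqrt M\big(1+\rho^{1-2/p}\sqrt u\big).
\end{equation}
Moreover, there is a set ${\cal N}\subset K$ with $\log\#{\cal N}\lesssim u^\gamma$ such that
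\begin{equation}\label{netineq}
\E\sup_{y\in K}|\pr\eps{F(y)}|\le C\sqrt M+\E\max_{y\in{\cal N}}|\pr\eps{F(y)}| .
\end{equation}
\end{proposition}

\pf{Proof}
Fix $t$. The function $\Phi(a,a')=ct^{-p}(\varphi_t(a)-\varphi_t(a'))$ satisfies the assumptions of Lemma \ref{level}. Indices with $|x_j|_2\le t$ contribute nothing, and there are at most $e^uMt^{-p}$ others. We can take $N=2\cdot3^pMt^{-p}$. Since $\varphi_t(a)$ is a $1$-Lipschitz function of $|a|^p$, we can take $\sigma=\min(\sqrt N,\rho t^{-p}\sqrt M)$. The left side of \eqref{modulus} is therefore at most
$$
C\sqrt M\sum_t\Big(t^{p/2-1}+\sqrt u\,\min(t^{p/2-1},\rho/t)\Big).
$$
As $p>2$, splitting the sum at $t=\rho^{2/p}$ gives \eqref{modulus}.

By \eqref{modulus} and Sudakov's minoration, the part of $F(K)$ within distance $\rho\sqrt M$ of one of its points is covered by $\exp(C\rho^{-2}+Cu\rho^{-4/p})$ balls of radius $\rho\sqrt M/2$ centered in $F(K)$. We have $F(0)=0$ and $|F(y)|_2^2\le|F(y)|_1\le M$. So we may start at $\rho=1$ and halve the radius until $\rho\le u^{-\gamma/2}$. The logarithm of the number of balls obtained is at most $C(u^\gamma+u^{1+2\gamma/p})=2Cu^\gamma$. Choose ${\cal N}$ so that $F({\cal N})$ is the set of their centers. For the final $\rho$, the right side of \eqref{modulus} is at most $2\sqrt M$. Bernoulli averages are dominated by Gaussian ones, and \eqref{netineq} follows.
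\eop

\subsection{Localization}\label{loc}

For the ball we have to replace $u^\gamma$ by $u$. The next proposition writes $F(y)$, up to a small error, as a combination of values of $F$ on small subspaces.

\begin{proposition}\label{local}
Assume \eqref{D} with $K=B_2^n$. There is a family ${\cal E}$ of at most $e^{Cu}$ subspaces $E\subset\R^n$, each with $\log\dim E\lesssim u^{1/\gamma}$, such that
$$
F(B_2^n)\subset C\,{\rm conv}\{\pm F(e):e\in E\cap B_2^n,\ E\in{\cal E}\}+Cu^{-\gamma/2}\sqrt M\,B_2^m .
$$
\end{proposition}

\pf{Proof}
If $P$ is an orthogonal projection of rank $d$, then H\"older's inequality in an orthonormal basis of its range gives
\begin{equation}\label{rank}
\sum_j|Px_j|_2^p\le d^{p/2}M .
\end{equation}
Set
$$
\rho=u^{-\gamma/2},\quad\tau=(\rho^2/2)^{1/p},\quad\de=\tau^2/2,\quad\theta=\rho\de^2,\quad\beta=\theta^{p+2}.
$$
All these numbers lie between $u^{-C}$ and $1$. Call $y\in B_2^n$ {\em large} if $|F(y)|_2>\rho\sqrt M$. We may assume that large vectors exist.

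\smallskip
{\em Step 1: a small set of directions.}
Since
$$
|F(y)|_2^2\le\tau^pM+\#\{j:|\pr{x_j}y|>\tau\},
$$
a large $y$ satisfies $|\pr{x_j}y|>\tau$ for more than $\tau^pM$ indices $j$. In particular $|y|_2^2>\de$. Let $y_1,\dots,y_N$ be large vectors with $|\pr{y_i}{y_l}|\le\de$ for $i\ne l$. Suppose that a given $x_j$ satisfies $|\pr{x_j}{y_i}|>\tau$ for $k$ values of $i$. Adding these $y_i$ with suitable signs gives $k^2\tau^2\le k+k^2\de$, that is, $k\le1/\de$. At most $e^uM\tau^{-p}$ of the $x_j$ have norm above $\tau$. Double counting yields
$$
N\le e^u\tau^{-2p}\de^{-1}\le e^{Cu}.
$$
Fix such a family with $N$ maximal. Then every large $y$ satisfies $|\pr y{y_i}|>\de$ for some $i$.

\smallskip
{\em Step 2: the subspaces.}
For each $i$ we define $E_0\subset E_1\subset\cdots$, starting from $E_0=\R y_i$. Let $P_k$ be the orthogonal projection onto $E_k$, let $d_k=\dim E_k$, and put
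$$
T_k=\sum_j|P_kx_j|_2^p\;x_j\otimes x_j .
$$
Let $E_{k+1}$ be spanned by $E_k$ and the eigenvectors of $T_k$ with eigenvalues greater than $\beta M$. By \eqref{rank}, the trace of $T_k$ is at most $d_k^{p/2}M$. Thus $d_{k+1}\le(2/\beta)d_k^{p/2}$, and by induction $\log d_k\le p^k\log(2/\beta)$. Let $J$ be the least integer with $p^J\ge u^{1/(2\gamma)}$. Then $J\gtrsim\log u$, and
$$
\log d_J\lesssim u^{1/(2\gamma)}\log u\lesssim u^{1/\gamma},\qquad\de^{-1/J}\lesssim1 .
$$
Let ${\cal E}$ consist of the $N$ spaces $E_J$.

\smallskip
{\em Step 3: removing one piece.}
Let $y$ be large, and choose $i$ as in Step 1. Then $\de<|P_0y|_2\le\dots\le|P_Jy|_2\le1$. Hence there is $k<J$ with
$$
|P_{k+1}y|_2\le\de^{-1/J}|P_ky|_2\lesssim|P_ky|_2 .
$$
Write $y=a+b+z$, where $a=P_ky$ and $a+b=P_{k+1}y$. Define $\Delta\in\R^m$ by
\begin{equation}\label{step}
F(y)=F(y-a)+F(a+b)-F(b)+\Delta .
\end{equation}
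Let $a_j,b_j,z_j$ be the scalar products of $x_j$ with $a,b,z$, and let $s_j=|a_j|+|b_j|+|z_j|$. Then $s_j\le3$ and $\sum_js_j^p\lesssim M$. Pairing the four terms of $\Delta_j$ in two ways, we get from the mean value theorem
$$
|\Delta_j|\le2p\min(|a_j|,|z_j|)\,s_j^{p-1}.
$$
The indices with $|a_j|\le\theta$ contribute at most $C\theta^2M$ to $|\Delta|_2^2$, because $2p-2\ge p$. The other indices satisfy $|P_kx_j|_2>\theta$. Since $z\perp E_{k+1}$, they contribute at most
$$
C\sum_{|a_j|>\theta}z_j^2\le C\theta^{-p}\pr{T_kz}z\le C\theta^{-p}\beta M=C\theta^2M .
$$
Thus $|\Delta|_2\lesssim\theta\sqrt M$. By homogeneity, $F(a+b)$ and $F(b)$ are multiples of elements of $F(E_J\cap B_2^n)$, with coefficients at most $|a+b|_2^p\lesssim|a|_2^2$.

\smallskip
{\em Step 4: iteration.}
We have $|y-a|_2^2=|y|_2^2-|a|_2^2$ and $|a|_2>\de$. Apply Step 3 to $y-a$, and continue until the remaining vector is not large. There are at most $\de^{-2}$ steps, and the numbers $|a|_2^2$ add up to at most $1$. Add the identities \eqref{step}. The coefficients have sum at most $C$. The errors, together with the value of $F$ at the remaining vector, have total norm at most $(C\de^{-2}\theta+\rho)\sqrt M\lesssim\rho\sqrt M$.
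\eop

\pf{Proof of Lemma \ref{bern}}
Khinchine's inequality gives $\|\pr\eps a\|_q\le\|a\|_{(q)}$ for $q\ge1$. By a theorem of Dilworth and Montgomery-Smith \cite{DM}, for every bounded ${\cal A}\subset\R^m$ and $q\ge1$,
\begin{equation}\label{DMS}
\Big\|\sup_{a\in{\cal A}}|\pr\eps a|\Big\|_q\lesssim\E\sup_{a\in{\cal A}}|\pr\eps a|+\sup_{a\in{\cal A}}\|a\|_{(q)} .
\end{equation}
We also use that the expected maximum of at most $e^{Cq}$ nonnegative random variables is at most $e^C$ times the largest of their $L_q$ norms.

The first assertion follows from \eqref{modulus} with $\rho=1$ and $y'=0$, from \eqref{DMS}, and from $\|F(y)\|_{(u)}\le\sqrt{uM}$.

For the second, put $\omega=\sup_{y\in K}\|F(y)\|_{(v)}$. By \eqref{DMS} it is enough to prove that $\E S\lesssim\sqrt M+\omega$. If $v=u^\gamma$, this is immediate from \eqref{netineq}.

Let $K=B_2^n$ and $v=u$. For $E\in{\cal E}$, apply Proposition \ref{net} inside $E$, to the projections of the $x_j$ and the body $E\cap B_2^n$. By \eqref{rank}, we may replace $u$ there by $2+(p/2)\log\dim E\lesssim u^{1/\gamma}$. The resulting net has at most $e^{Cu}$ points. Hence $S_E=\sup_{e\in E\cap B_2^n}|\pr\eps{F(e)}|$ has mean at most $C(\sqrt M+\omega)$. By \eqref{DMS} the same bound holds for $\|S_E\|_u$, and therefore for $\E\max_{E\in{\cal E}}S_E$.

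Finally, take the set ${\cal N}$ of Proposition \ref{net} for the whole ball, and decompose each $F(y)$, $y\in{\cal N}$, by Proposition \ref{local}. The sub-Gaussian maximal inequality, applied to the error terms, gives
$$
\E\max_{y\in{\cal N}}|\pr\eps{F(y)}|\lesssim\E\max_{E\in{\cal E}}S_E+u^{-\gamma/2}\sqrt{M\log(2\#{\cal N})}\lesssim\sqrt M+\omega .
$$
Now use \eqref{netineq}.
\eop

\subsection{Connected sets of sample points}\label{conn}

\pf{Proof of Lemma \ref{sample}}
Suppose first that $W\ge v$, and put $M'=2v/\la^2=2W^2/v\ge2v$. By \eqref{O}, $m\E|\pr Xy|^{2p}\le M'$ for $y\in K$. Also $m\E|X|_2^{2p}\le e^uW^2\le e^{2v}M'$. Theorem \ref{core}(i), with $(2p,M',2v)$ in place of $(p,M,u)$, gives
$$
\|Q\|_v\le\la^2\Big\|\sup_{y\in K}\sum_j|\pr{X_j}y|^{2p}\Big\|_v\lesssim\la^2M'=2v .
$$

From now on $W<v$, so that $M\le v^2$. Also $\la\le v$, since $W\ge1$. Let $\nu$ be $m$ times the law of $X$, and let $\Pi$ be the nearest point projection onto $K$. Put $\rho=\de^2/8$ and $k_0=\lfloor8/\de^2\rfloor\le8v^{2/p}$. Define a symmetric relation on $B_2^n$ and a number $\Lambda$ as follows:
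$$
\begin{array}{lll}
K=B_2^n:&x\sim x'\ \text{ if }\ |\pr x{x'}|>\rho,&\Lambda=M\rho^{-p};\\[2pt]
K\ne B_2^n:&x\sim x'\ \text{ if }\ |x|_2,|x'|_2>\rho,&\Lambda=e^uM\rho^{-p}.
\end{array}
$$
In both cases \eqref{N} gives $\nu\{x:x\sim x'\}\le\Lambda$ for every $x'\in B_2^n$, and $\nu\{|x|_2>\rho\}\le e^u\Lambda$. Moreover,
\begin{equation}\label{budget}
k_0\log(v\Lambda)\lesssim v .
\end{equation}
Indeed, $v^{2/p}\log v\lesssim v$, and in the second case $v^{2/p}u=v$.

A sequence $\sigma=(j_1,\dots,j_k)$ of distinct indices, with $1\le k\le k_0$, is called {\em connected} if $|X_{j_1}|_2>\rho$ and each $X_{j_i}$ with $i\ge2$ is related to an earlier term. Maxima over $\sigma$ are taken over connected sequences, and an empty maximum is $0$.

\smallskip
{\em Step 1: the points of a connected sequence.}
We show that
$$
Q_1=\max_\sigma\sup_{y\in K}\la\sum_{j\in\sigma}|\pr{X_j}y|^p
$$
satisfies $\|Q_1\|_v\lesssim v$. Given $\sigma$ and $b\in(\de{\mathbb Z}\cap[-1,1])^k$, define
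$$
z_0=0,\qquad z_i=\Pi(z_{i-1}+b_iX_{j_i}),\qquad T(\sigma,b)=\la\sum_{i\le k}|\pr{X_{j_i}}{z_{i-1}}|^p .
$$
For $y\in K$ choose the $b_i$ successively, by rounding $h_i=\pr{X_{j_i}}{y-z_{i-1}}$ towards zero to a multiple of $\de$. Then
$$
|y-z_i|_2^2\le|y-z_{i-1}|_2^2-2b_ih_i+b_i^2\le|y-z_{i-1}|_2^2-b_i^2 .
$$
Hence $|h_i|\le1$, $\sum b_i^2\le1$, and $\sum|h_i|^p\le\sum h_i^2\le2+2k_0\de^2\le18$. It follows that
$$
Q_1\lesssim\la+\max_{\sigma,b}T(\sigma,b).
$$

For fixed $\sigma$ and $b$, the vector $z_{i-1}\in K$ depends only on $X_{j_1},\dots,X_{j_{i-1}}$. By \eqref{O} and $e^t\le2\cosh t$, the $\nu$-integral of $\exp(\la|\pr x{z_{i-1}}|^p)$ over the points $x$ related to one of these vectors is at most $2v+2k_0\Lambda$. There are at most $m^k$ sequences of length $k$. Integrating from the last variable to the first and using \eqref{budget}, we get
\begin{equation}\label{count}
\E\sum_{\sigma\ {\rm connected}}\ \sum_be^{T(\sigma,b)}\le\sum_{k\le k_0}(3/\de)^k\,e^u\Lambda\,(2v+2k_0\Lambda)^{k-1}\le e^{Cv}.
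\end{equation}
The claim follows from \eqref{exp}. Inequality \eqref{count} also bounds the expected number of connected sequences.

\smallskip
{\em Step 2: the other points.}
To each $\sigma$ we attach a set ${\cal Z}(\sigma)\subset K$. If $K=B_2^n$, it consists of the normalized nonzero vectors $\sum_{j\in\sigma}n_jX_j$ with integers $|n_j|\le k_0$. Otherwise it consists of the vectors obtained from $0$ by at most $k_0$ moves $z\mapsto\Pi(z\pm\de X_j/2)$ with $j\in\sigma$. In both cases ${\cal Z}(\sigma)$ depends only on $(X_j)_{j\in\sigma}$ and has at most $(2k_0+1)^{k_0}\le e^{Cv}$ elements. Put
$$
Q_2=\max_\sigma\max_{z\in{\cal Z}(\sigma)}\sum_{j\notin\sigma}H\big(\la|\pr{X_j}z|^p\big).
$$
We have $e^{H(t)}-1\le4(\cosh t-1)$ for $t\ge0$. By \eqref{O}, conditionally on $(X_j)_{j\in\sigma}$, the exponential of each of these sums has mean at most $e^{4v}$. With \eqref{count} this gives $\E e^{Q_2}\le e^{Cv}$, so $\|Q_2\|_v\lesssim v$.

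Since $H(t)\le t$, for every connected $\sigma$ and every $z\in{\cal Z}(\sigma)$,
\begin{equation}\label{good}
\sum_{j=1}^mH\big(\la|\pr{X_j}z|^p\big)\le Q_1+Q_2 .
\end{equation}

\smallskip
{\em Step 3: $Q\lesssim Q_1+Q_2$.}
Fix $y\in K$ and start from $z=0$. As long as some $j$ satisfies $|\pr{X_j}{y-z}|>\de/2$, replace $z$ by $z\pm\de X_j/2$, with the sign of $\pr{X_j}{y-z}$. If $K\ne B_2^n$, apply $\Pi$ after each move. Each move lowers $|y-z|_2^2$ by at least $\de^2/4$. So after at most $4/\de^2$ moves,
$$
|y-z|_2\le1,\qquad\max_{j\le m}|\pr{X_j}{y-z}|\le\de/2 .
$$
Let $J$ be the set of indices used. Every $j\in J$ has $|X_j|_2>\de/2$. If $J$ is empty, then $y$ contributes nothing to $Q$, so assume it is not. We shall use that $H(bt)\le\max(b,b^2)H(t)$ for $b\ge0$.

If $K\ne B_2^n$, any ordering $\sigma$ of $J$ is connected, and $z\in{\cal Z}(\sigma)$. Whenever $|\pr{X_j}y|>\de$, we have $|\pr{X_j}y|\le2|\pr{X_j}z|$. Thus \eqref{good} finishes the proof in this case.

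Let $K=B_2^n$. Then $z=\sum_{j\in J}b_jX_j$ with $b_j\in(\de/2){\mathbb Z}$ and $\sum|b_j|\le2/\de$. Join $i,i'\in J$ by an edge if some sample point is related to both $X_i$ and $X_{i'}$. Let $J_1,\dots,J_N$ be the components of this graph, and let $z^{(l)}=\sum_{j\in J_l}b_jX_j$. Since $X_i\sim X_i$ for $i\in J$, points of different components are unrelated. Therefore
$$
\sum_l|z^{(l)}|_2^2\le|z|_2^2+\rho(2/\de)^2\le5 .
$$
Each sample point is related to points of at most one component, so
$$
|\pr{X_j}z|\le\max_l|\pr{X_j}{z^{(l)}}|+\de/4 .
$$
Hence $|\pr{X_j}y|>\de$ implies $|\pr{X_j}y|\le4\max_l|\pr{X_j}{z^{(l)}}|$.

Take a spanning tree of $J_l$, and for each of its edges add to $J_l$ the index of one sample point related to both ends. The resulting set has at most $k_0$ elements and can be listed as a connected sequence $\sigma$. If $z^{(l)}\ne0$, then $z^{(l)}/|z^{(l)}|_2\in{\cal Z}(\sigma)$. By \eqref{good}, the sum defining $Q$ at the point $y$ is at most
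$$
\sum_l\sum_{j=1}^mH\big(4^p\la|\pr{X_j}{z^{(l)}}|^p\big)\lesssim\sum_l|z^{(l)}|_2^2\,(Q_1+Q_2)\le5(Q_1+Q_2).
$$
This proves Lemma \ref{sample}, and completes the proofs of Theorems \ref{core} and \ref{main}.
\eop

\section{Optimality of the level of the quantile}\label{sec3}

\begin{proposition}\label{sharp}
Let $p>2$. If $\ell$ is replaced by a function $\ell_0(r)\ge1$ with $\ell_0(r)=o((\log r)^{p/(p-2)})$, then no constant $C_p$ makes \eqref{mainE} true for all symmetric convex bodies. If $\ell_0(r)=o(\log r)$, then no constant makes it true for all Euclidean balls.
\end{proposition}

\pf{Proof}
Let $X$ be uniform on the standard basis $e_1,\dots,e_n$, and let $m=n^2$. Let $k\le\sqrt n$ be a positive integer, $\tau=k^{-1/2}$, and $K=B_2^n\cap[-\tau,\tau]^n$. Then $D=\kappa=1$, $B=\tau^{p-2}/n$ and $n^{2/p}\le r\le n^2$. Let $\ell_n$ be the supremum of $\ell_0$ on $[n^{2/p},n^2]$.

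Let $N_i$ be the number of sample points equal to $e_i$. It is binomial with mean $n$, so $\Prob(N_i\ge n+c\sqrt{n\log n})\ge n^{-1/4}$ for large $n$. These events are negatively correlated. By Chebyshev's inequality, at least $k$ of them occur with probability tending to $1$. Let $y$ equal $\tau$ on $k$ such coordinates and $0$ elsewhere. This shows that
$$
m\,\E V_p(K)\gtrsim\tau^{p-2}\sqrt{n\log n}.
$$
For fixed $y\in K$, the variance of $\sum_j|\pr{X_j}y|^p$ is at most $n\tau^{2p-2}$. By Bernstein's inequality,
$$
m\Big(A^2+A\sqrt B+w\big(K,e^{-\ell_0(r)}/8\big)\Big)\lesssim\sqrt{n\tau^{p-2}}+\tau^{p-1}\sqrt{n\ell_n}+\ell_n .
$$
If $k$ and $\ell_n$ are bounded by powers of $\log n$, the ratio of this upper bound to the lower bound is
$$
\Big(\frac{k^{(p-2)/2}}{\log n}\Big)^{1/2}+\Big(\frac{\ell_n}{k\log n}\Big)^{1/2}+o(1).
$$
In the first case choose $k$ with $\ell_n/\log n=o(k)$ and $k=o((\log n)^{2/(p-2)})$. In the second take $k=1$, so that $K=B_2^n$. In both cases the ratio tends to $0$.
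\eop

\section{When the linear functionals have a moment of order greater than $p$}\label{sec4}

In this section the constants may depend on $p$, $s$ and $a$. We need a bound for the number of large scalar products. It is a version of the margin argument of \cite{LST}.

\begin{lemma}\label{margin}
Let $|X|_2\le1$, $K\subset B_2^n$ and $t,\mu>0$. Assume that $m\Prob(|\pr Xy|>t/4)\le\mu$ for all $y\in K$. Put $N(y)=\#\{j:|\pr{X_j}y|>t/2\}$. Then for every $\theta>0$,
$$
\E\sup_{y\in K}N(y)\lesssim\frac{\mu e^\theta+t^{-2}\log(e+m/\mu)}\theta .
$$
\end{lemma}

\pf{Proof}
Use the measures $\G_y$ on $\R^n$ with $\eta=t/\sqrt{32\log(e+m/\mu)}$. By symmetry of the Gaussian law, $N(y)\le2\int N\,d\G_y$. For $y\in K$,
$$
\int\E N\,d\G_y\le\mu+2me^{-t^2/(32\eta^2)}\le3\mu .
$$
Put $\varphi=\theta N-e^\theta\E N$. For each $z$ the variable $N(z)$ is binomial, so $\E e^{\varphi(z)}\le1$. By \eqref{DV},
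$$
\frac\theta2\sup_{y\in K}N(y)\le3\mu e^\theta+\frac1{2\eta^2}+\log\int e^\varphi\,d\G_0 .
$$
The last term has nonpositive mean.
\eop

\pf{Proof of Theorem \ref{moments}}
By \eqref{trunc} we may pass to the vector $\tilde X/R$, which we call $X$ again. Thus $|X|_2\le1$ and $\E|\pr Xy|^s\le2R^{-s}$ for $y\in K$. Put
$$
Z_t=\sup_{y\in K}\Big|\sum_j\eps_j\varphi_t(\pr{X_j}y)\Big| .
$$
By symmetrization it suffices to prove that
\begin{equation}\label{goal}
\sum_t\E Z_t\lesssim1+R^{a-p}\sqrt m .
\end{equation}
We apply Lemma \ref{level} conditionally on the sample, with $U=K\times\{0\}$. The choice $N=\sigma^2=m$ gives $\E Z_t\lesssim t^{p-1}\sqrt m$. So the levels $t\le1/R$ contribute at most $CR^{1-p}\sqrt m\le CR^{a-p}\sqrt m$.

From now on $t>1/R$. Put
$$
\mu_t=2m\Big(\frac4{Rt}\Big)^s,\qquad h_t=\frac{\log(eRt)}{t^2},\qquad N_t=\sup_{y\in K}\#\{j:|\pr{X_j}y|>t/2\}.
$$
Lemma \ref{margin} gives
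\begin{equation}\label{Nt}
\E N_t\lesssim(\mu_te^\theta+h_t)/\theta\qquad(\theta>0).
\end{equation}
Clearly $Z_t\lesssim t^pN_t$. Lemma \ref{level} with $N=\sigma^2=N_t+\mu_t$ also gives $\E Z_t\lesssim t^p\sqrt{(\E N_t+\mu_t)h_t}$. Take $\theta=1$, and use the first bound if $\mu_t\le h_t$ and the second otherwise. We obtain
$$
\E Z_t\lesssim t^p\sqrt{\mu_th_t}+t^ph_t .
$$
Let $\beta=a-p+s/2>0$. Since $a\ge1$,
$$
\sum_{t>1/R}t^p\sqrt{\mu_th_t}\lesssim R^{a-p}\sqrt m\sum_{t>1/R}(Rt)^{-\beta}\sqrt{\log(eRt)}\lesssim R^{a-p}\sqrt m .
$$
Since $R\ge2$, for every $t_0\le1$ we also have
\begin{equation}\label{rest}
\sum_{1/R<t\le t_0}t^ph_t\lesssim t_0^{p-2}\log R .
\end{equation}

If $m\ge R^{s-\beta}$, then $R^{a-p}\sqrt m\ge R^{\beta/2}\gtrsim\log R$, and \eqref{goal} follows with $t_0=1$.

If $m<R^{s-\beta}$, take $t_0=R^{-\beta/(2s)}$. Then the right side of \eqref{rest} is bounded by a constant. For $t>t_0$ we have $\mu_t\lesssim R^{-\beta/2}$, and \eqref{Nt} with $\theta=(\beta/2)\log R$ gives $\E N_t\lesssim t^{-2}$. Hence $\E Z_t\lesssim t^{p-2}$ for these levels, and their sum is bounded. This proves \eqref{goal}.
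\eop

\noindent{\bf Remark.}
The usual coupon collector example shows that the assumption $s>p$ is needed. Let $X=\sqrt n\,e_i$ with probability $n^{-p/2}$ for each $i\le n$, and $X=0$ otherwise. Then $\E|\pr Xy|^p\le1$ on $B_2^n$, with equality at each $e_i$. If $m=o(n^{p/2}\log n)$, then with probability tending to $1$ one of the vectors $\sqrt n\,e_i$ is absent from the sample, and $V_p(B_2^n)\ge1$.

\begin{thebibliography}{99}

\bibitem{ALPT} R. Adamczak, A. E. Litvak, A. Pajor, N. Tomczak-Jaegermann, Quantitative estimates of the convergence of the empirical covariance matrix in log-concave ensembles, J. Amer. Math. Soc. 23 (2010), 535--561.

\bibitem{AA} I. Aden-Ali, On the injective norm of sums of random tensors and the moments of Gaussian chaoses, arXiv:2503.10580.

\bibitem{ACS} O. Al-Ghattas, J. Chen, D. Sanz-Alonso, Sharp concentration of simple random tensors, arXiv:2502.16916.

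\bibitem{BLM} J. Bourgain, J. Lindenstrauss, V. Milman, Approximation of zonoids by zonotopes, Acta Math. 162 (1989), 73--141.

\bibitem{CLW} N. Cesa-Bianchi, P. M. Long, M. K. Warmuth, Worst-case quadratic loss bounds for prediction using linear functions and gradient descent, IEEE Trans. Neural Networks 7 (1996), 604--619.

\bibitem{DKM1} F. Dai, E. Kosov, N. Murasko, Empirical approximation of $L_p$ norms, arXiv:2606.00347.

\bibitem{DKM2} F. Dai, E. Kosov, N. Murasko, Empirical approximation of $L_p$ norms for $p\in(2,\infty)$, arXiv:2611.08896.

\bibitem{DM} S. J. Dilworth, S. J. Montgomery-Smith, The distribution of vector-valued Rademacher series, Ann. Probab. 21 (1993), 2046--2052.

\bibitem{GR} O. Gu\'edon, M. Rudelson, $L_p$-moments of random vectors via majorizing measures, Adv. Math. 208 (2007), 798--823.

\bibitem{K} E. Kosov, Marcinkiewicz-type discretization of $L^p$-norms under the Nikolskii-type inequality assumption, J. Math. Anal. Appl. 504 (2021), 125358.

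\bibitem{LST} J. Langford, J. Shawe-Taylor, PAC-Bayes and margins, Advances in Neural Information Processing Systems 15 (2002).

\bibitem{La} R. Lata\l a, On the spectral norm of Rademacher matrices, preprint, 2024.

\bibitem{LS} R. Lata\l a, W. \'Swi\c atkowski, Norms of randomized circulant matrices, Electron. J. Probab. 27 (2022).

\bibitem{LT} M. Ledoux, M. Talagrand, Probability in Banach Spaces, Springer, 1991.

\bibitem{LR} T. Leighton, S. Rao, Multicommodity max-flow min-cut theorems and their use in designing approximation algorithms, J. ACM 46 (1999), 787--832.

\bibitem{LW} N. Littlestone, M. K. Warmuth, Relating data compression and learnability, manuscript, 1986.

\bibitem{N} A. B. J. Novikoff, On convergence proofs on perceptrons, Proc. Sympos. Math. Theory of Automata (1962), 615--622.

\bibitem{PT} D. M. Pellegrino, E. V. Teixeira, Sharp discretization of $L_p$ norms, arXiv:2611.40087.

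\bibitem{R} M. Rudelson, Random vectors in the isotropic position, J. Funct. Anal. 164 (1999), 60--72.

\bibitem{T} K. Tikhomirov, Sample covariance matrices of heavy-tailed distributions, Int. Math. Res. Not. (2018), arXiv:1606.03557.

\bibitem{V} R. Vershynin, Approximating the moments of marginals of high-dimensional distributions, Ann. Probab. 39 (2011), 1591--1606.

\bibitem{Z} N. Zhivotovskiy, Dimension-free bounds for sums of independent matrices and simple tensors via the variational principle, arXiv:2108.08198.

\end{thebibliography}

\end{document}
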